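# Chow motives of isogenous hyper-Kähler varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huybrechts proved that every rational Hodge isometry between K3 surfaces lifts to an isomorphism of Chow motives. We prove this in every dimension, compatibly with the intersection product, for moduli spaces of stable twisted complexes on K3 surfaces. These include all varieties of $K3^{[n]}$-type of Picard rank at least four. In particular, each such moduli space has the Chow motive and the Chow ring of a Hilbert scheme of points.

## 1. Introduction

Varieties are complex and projective. Chow groups and motives have rational coefficients. An *isogeny* between hyper-Kähler varieties is a Hodge isometry $H^2(X,\mathbb Q)\to H^2(X',\mathbb Q)$ for the Beauville–Bogomolov forms. A *Frobenius isomorphism* is an isomorphism of Chow motives $\mathfrak h(X)\to\mathfrak h(X')$ that respects the intersection product and the degree map $\varepsilon:\mathfrak h(X)\to\mathbb 1(-\dim X)$.

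### Known results

- Huybrechts [H1, Thm 0.2] proved that every isogeny of K3 surfaces lifts to an isomorphism of Chow motives.
- Fu and Vial [FV] showed that the lift can be chosen to be a Frobenius isomorphism. They deduced that $\mathfrak h(S^{[n]})\simeq\mathfrak h(S'^{[n]})$ for isogenous $S,S'$.
- Bülles [Bü] showed that the motive of a moduli space of stable twisted complexes on $S$ is a summand of a sum of Tate twists of motives of powers of $S$.
- Markman [M3] proved that isogenies in $K3^{[n]}$-type are algebraic.
- Maulik, Shen and Yin [MSY] proved that isogenous varieties of $K3^{[n]}$-type have isomorphic *homological* motives, compatibly with products. Abuaf [Ab] proved the homological statement for arbitrary derived equivalent hyper-Kähler varieties.
- For *Chow* motives, [MSY, Thm 0.8] compares moduli spaces of untwisted sheaves on one K3 surface of Picard rank one. That result assumes the conjectural Franchetta property for powers of K3 surfaces.

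### New results

**Theorem A.** *Let $X,X'$ be of $K3^{[n]}$-type, and assume that*
$$\text{the quadratic space }\mathrm{NS}(X)_{\mathbb Q}\oplus\langle 2n-2\rangle\text{ has a nonzero isotropic vector.}\tag{$\star$}$$
*Then every isogeny $H^2(X,\mathbb Q)\to H^2(X',\mathbb Q)$ is induced by a Frobenius isomorphism $\mathfrak h(X)\to\mathfrak h(X')$ that preserves the Chern classes. Conversely, every Frobenius isomorphism induces an isogeny.*

For $n=1$, condition $(\star)$ is automatic and the statement is the theorem of Huybrechts and Fu–Vial, which we use. From now on $n\ge2$.

Condition $(\star)$ says that Markman's extension of $H^2(X,\mathbb Z)$ contains a nonzero isotropic Hodge class. By the Torelli theorem, this holds exactly when $X$ is birational to a moduli space of stable twisted sheaves on a K3 surface; see [Ad, Prop. 4], [H2, Prop. 4.1] and [PM]. By Meyer's theorem, it holds whenever $\rho(X)\ge4$.

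**Theorem B.** *Let $S$ be any K3 surface and $\alpha\in\mathrm{Br}(S)$. Let $M$ be a $2n$-dimensional moduli space of stable objects in $D^b(S,\alpha)$, for a primitive Mukai vector and a generic stability condition in Bridgeland's component. Then there is a Frobenius isomorphism $\mathfrak h(M)\simeq\mathfrak h(S^{[n]})$ that preserves the Chern classes. In particular, $\mathrm{CH}^*(M)\simeq\mathrm{CH}^*(S^{[n]})$ as graded rings.*

This removes both the Franchetta hypothesis and the Picard rank hypothesis from [MSY, Thm 0.8], and it allows Brauer classes.

**Corollary C.** *Let $X$ be of $K3^{[n]}$-type and satisfy $(\star)$.*

1. *If $X'$ is of $K3^{[n]}$-type and $D^b(X)\simeq D^b(X')$, then there is a Frobenius isomorphism $\mathfrak h(X)\simeq\mathfrak h(X')$.*
2. *$X$ has a multiplicative Chow–Künneth decomposition.*
3. *The subring of $\mathrm{CH}^*(X)$ generated by divisors injects into cohomology.*

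Part 1 is the multiplicative Orlov conjecture of [FV] for these varieties. Part 3 is Beauville's weak splitting conjecture for them. It was known for Hilbert schemes [MN] and when $\mathrm{NS}(X)$ itself is isotropic [R2].

We do not treat the varieties of Picard rank at most three that fail $(\star)$, nor Hodge isomorphisms that are not isometries.

### Method

We push products of Chern characters of the universal object from $M\times S^m$ to $S^m$. We show that the resulting cycles satisfy a formula like Wick's formula for Gaussian moments. This forces them to be determined by their cohomology classes, without any finite-dimensionality assumption on $\mathfrak h(S)$.

Several ideas are borrowed.

- Section 5 uses the recursion of [EGL, Ne], solved in the manner of the Dyson–Schwinger equations of [Nek].
- Section 6 combines non-abelian localization [HL3, KM] with the principle that a surjective cosection kills a virtual class [KL].
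- Section 7 uses the description of twisted Picard varieties as Tate–Shafarevich twists, due to Markman and Huybrechts–Mattei; see [HM].
- Section 8 uses spaces of extensions, as in the Brill–Noether theory of Markman and Yoshioka and in [BM2].

## 2. Notation and cited results

### 2.1. The Beauville–Voisin ring

Let $o\in\mathrm{CH}_0(S)$ be the Beauville–Voisin class. Put
$$A=\mathbb Q\oplus\mathrm{NS}(S)_{\mathbb Q}\oplus\mathbb Qo .$$
This is a subring of both $\mathrm{CH}^*(S)$ and $H^*(S,\mathbb Q)$. For dual bases $D_i,D^i$ of $\mathrm{NS}(S)_{\mathbb Q}$, let
$$\delta=\Delta-o\times S-S\times o-\sum D_i\times D^i.$$
This is the projector defining the transcendental motive $\mathfrak t(S)$.

By [BV], we have $c_2(S)=24o$ and $\delta\cdot\mathrm{pr}_1^*D=\delta\cdot\mathrm{pr}_1^*o=0$ for divisors $D$. The decomposition of the small diagonal in [BV] reads $\delta_{01}\delta_{02}=o_0\,\delta_{12}$ on $S^3$.

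For $Z$ smooth and $e\in\mathrm{CH}^*(Z\times S)$, let $e^{\rm tr}$ be the image of $e$ under $\delta$, and let $e|_o$ be its restriction to $Z\times o$. Then $e-e^{\rm tr}\in\mathrm{CH}^*(Z)\otimes A$, and the identities above give
$$(ee')^{\rm tr}=e|_o\,e'^{\rm tr}+e'|_o\,e^{\rm tr}.\tag{1}$$

We use the K3 case of Theorem A in the following form ([H1, Thm 0.1] and [FV, §1.2]).

**(K3)** *The transcendental part of an isogeny of K3 surfaces is induced by an isomorphism $\Gamma:\mathfrak t(S)\to\mathfrak t(S')$ whose inverse is its transpose. In particular, $(\Gamma\otimes\Gamma)\delta=\delta'$.*

### 2.2. Moduli spaces

Represent $\alpha$ by a B-field $B\in H^2(S,\mathbb Q)$ orthogonal to $\mathrm{NS}(S)$, with $B=0$ if $\alpha$ is trivial. Choose $N$ with $NB$ integral. Twisted sheaves are the weight one sheaves on the $\mu_N$-gerbe with class $NB \bmod N$.

We use the Chern character with values in the rational Chow ring, as in [H1, §2.1]. The cohomology classes of the Mukai vectors $\mathrm{ch}(E)\sqrt{\mathrm{td}_S}$ form an even lattice $\Lambda\subset A$ of signature $(2,\rho(S))$ for the pairing $(x,y)=-\int x^\vee y$. Up to the sign convention for $B$,
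$$\Lambda=A\cap e^{-B}H^*(S,\mathbb Z).$$
Its rank zero part is $\mathrm{NS}(S)\oplus\mathbb Zo$, and it is stable under multiplication by integral divisor classes.

By a *vector* we mean a primitive $v\in\Lambda$ with $v^2>0$. Let $\mathrm{Stab}^\dagger$ be Bridgeland's component of the space of stability conditions. Call $\sigma\in\mathrm{Stab}^\dagger$ *generic* for $v$ if all $\sigma$-semistable objects of class $v$ are stable. We use the following facts [Br, To, Yo, BM1].

- Walls for $v$ are locally finite, and $\sigma$ is generic outside them. Every stable object has a class of square at least $-2$.
- For generic $\sigma$, the moduli space $M=M_\sigma(v)$ is of $K3^{[n]}$-type, where $v^2=2n-2$. The Mukai map $\theta:v^\perp\to H^2(M,\mathbb Q)$ is a Hodge isometry, with $v^\perp$ taken in $H^*(S,\mathbb Q)$.
- Gieseker moduli spaces for generic polarizations occur among the $M_\sigma(v)$.
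- Suppose that the real and imaginary parts of $\Omega\in\Lambda_{\mathbb C}$ span a positive definite plane orthogonal to no $(-2)$-class. Then $(\Omega,\cdot)$ or its conjugate is the central charge of a point of $\mathrm{Stab}^\dagger$.

### 2.3. Descendents

Let $\mathcal E$ be a universal object on $M\times S$, possibly twisted along $M$. Put $u=\mathrm{ch}(\mathcal E)\sqrt{\mathrm{td}_S}$. For a class $x$ on $S$, write
$$(x,u)=-\mathrm{pr}_{M*}(x^\vee u)=\sum_k u_k(x),$$
where $u_k(x)$ has codimension $k$. We use this in Chow groups for $x\in A$, and in cohomology for all $x\in H^*(S,\mathbb Q)$. Thus $u_0(x)=(x,v)$, and $u_1=\theta$ on $v^\perp$.

We always *normalize* $u$ by replacing it with $e^{-\ell}u$, where $\ell=u_1(v)/v^2$. The normalized class does not depend on the choice of $\mathcal E$.

Let $\tau_k$ be the codimension $k+2$ part of $u^{\rm tr}$. There is no such part in codimension less than two. Define $\tau(f)$ linearly in $f\in\mathbb Q[\xi]$ by $\tau(\xi^k/k!)=\tau_k$. For a polynomial $c$ in the symbols $u_k(x)$ with $x\in A$, define the *descendent integral*
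$$\langle c\mid f_1,\dots,f_m\rangle_M=\mathrm{pr}_{S^m*}\Big(c\cdot\prod_{i=1}^m\tau(f_i)_i\Big)\in\mathrm{CH}^*(S^m).$$
The subscript $i$ refers to the $i$-th copy of $S$.

Define the Mukai motive $\mathsf H=(A\otimes\mathbb 1)\oplus\mathfrak t(S)(1)$. It is self-dual through the Mukai pairing and $\delta$. The classes $u_k(x)$ and $\tau_{k-1}$ together define a morphism $u_k:\mathsf H(-k)\to\mathfrak h(M)$. The descendent integrals are the components of the morphisms $\varepsilon\circ(u_{k_1}\cdots u_{k_m})$.

Contracting along $\mathsf H$ gives classes $(u_k,u_l)\in\mathrm{CH}^{k+l}(M\times M)$. By Grothendieck–Riemann–Roch,
$$w:=\sum_{k,l}(-1)^k(u_k,u_l)$$
is the normalized Chern character of $-R\mathcal Hom_{\rm pr}(\mathcal E_1,\mathcal E_2)$. Then
$$\Delta_M=c_{2n}(w),\qquad \mathrm{ch}(T_M)=2+w|_{\Delta},\tag{2}$$
where $c_{2n}(w)$ is the Chern class associated with the Chern character $w$.

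The first identity is Markman's formula [M1, Thm 1 and Lemma 4]; see [MZ] and [Bü, §2.1] for complexes and Brauer classes. It holds for any two universal families. Being polynomial in the twisting divisors, it also holds for the normalized class.

We also use Markman's monodromy theorem [M2], in the form [Ob, Thm 2.9].

**(Mon)** *There are universal functions $J_{k_1,\dots,k_m}$ with the following property. For every fine Gieseker moduli space $M$ as above on an untwisted K3 surface, and all $x_i\in H^*(S,\mathbb Q)$,*
$$\int_Mu_{k_1}(x_1)\cdots u_{k_m}(x_m)=J_{k_1,\dots,k_m}\big(\mathrm{Gram}(v,x_1,\dots,x_m)\big).\tag{3}$$

## 3. Wick sequences

Let $f,g\in\mathbb Q[\xi]$ have antiderivatives $F,G$. Let $F_j\in\mathbb Q[t,q]$ be the coefficient of $\zeta^j$ in $F(t+\zeta+q/\zeta)$, and define $G_j$ likewise. Put
$$C(f,g)=-\sum_{j\ge1}j\,q^jF_jG_j\in q\,\mathbb Q[t,q].$$

A *Wick sequence* is a collection of multilinear maps $I:\mathbb Q[\xi]^m\to\mathrm{CH}^*(S^m)$, for $m\ge0$, of the form
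$$I(f_1,\dots,f_m)=\sum_\pi\lambda\Big(\prod_{\{i,j\}\in\pi}C(f_i,f_j)\Big)\prod_{\{i,j\}\in\pi}\delta_{ij}.$$
Here $\pi$ runs over the perfect matchings of $\{1,\dots,m\}$, and $\lambda:\mathbb Q[t,q]\to\mathbb Q$ is a linear form **independent of $m$**. Wick sequences form a vector space.

**Lemma 3.1.** *If $I$ is a Wick sequence, so is $(\partial I)(f_1,\dots,f_m)=\sum_iI(f_1,\dots,f_i',\dots,f_m)$.*

*Proof.* We have $C(f',g)+C(f,g')=\partial_tC(f,g)$. So it suffices to replace $\lambda$ by $\lambda\circ\partial_t$. ∎

The lemma will be used to change normalizations. Multiplying $u$ by $e^\ell$ replaces $\tau(f)$ by $\sum_j\ell^j\tau(f^{(j)})/j!$. It therefore acts on the products $\prod_i\tau(f_i)_i$ as $\exp(\ell\partial)$.

**Lemma 3.2.** *A Wick sequence whose values are homologically trivial is zero.*

*Proof.* The class of $\delta$ in cohomology is nonzero. The cases $m=0$ and $m=2$ therefore give $\lambda(1)=0$ and $\lambda(C(f,g))=0$ for all $f,g$. It suffices to show that the $C(f,g)$ span $q\,\mathbb Q[t,q]$.

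Extend $F(x)G(y)\mapsto C(F',G')$ to a linear map $\widetilde C$ on $\mathbb Q[x,y]$. It preserves degrees if $\deg t=1$ and $\deg q=2$. For $p\ge1$, expanding $x^i$ in powers of $x-t$ gives
$$\widetilde C\big(x^i(x-y)^{2p}\big)=c_p\,t^iq^p+(\text{terms divisible by }q^{p+1}).$$

To compute $c_p$, set $t=0$ and $q=1$, and use
$$\zeta+\zeta^{-1}-\eta-\eta^{-1}=(\zeta-\eta)(1-\zeta^{-1}\eta^{-1}).$$
The coefficient of $\zeta^j\eta^j$ in the $2p$-th power of this expression is $(-1)^j\binom{2p}p\binom{2p}{p+j}$. Hence
$$c_p=-\binom{2p}{p}\sum_{j\ge1}(-1)^jj\binom{2p}{p+j}=\binom{2p}p\binom{2p-2}{p-1}\neq0.$$
The claim follows by triangularity in each degree. ∎

Call $M$ *good* if it has both of the following properties.

- **(W)** For every $c$, the descendent integrals $\langle c\mid\cdots\rangle_M$ form a Wick sequence.
- **(U)** Formula (3) holds for $M$.

**Theorem 3.3.** *Every moduli space $M_\sigma(v)$ as in §2.2 is good.*

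This is proved in Sections 5–8. We first deduce the main results from it.

## 4. Proofs of Theorems A and B and of Corollary C

Let $M,M'$ be $2n$-dimensional moduli spaces on $(S,\alpha)$ and $(S',\alpha')$, with vectors $v,v'$. Let $\psi:H^2(M,\mathbb Q)\to H^2(M',\mathbb Q)$ be an isogeny.

Extend $\theta'^{-1}\psi\theta$ by $v\mapsto v'$ to a Hodge isometry $g:H^*(S,\mathbb Q)\to H^*(S',\mathbb Q)$. It is the sum of an isometry $A\to A'$ and a Hodge isometry of the transcendental parts. By Witt's theorem, the latter extends to an isogeny from $S$ to $S'$. So (K3) lifts $g$ to an isomorphism $\mathsf H\simeq\mathsf H'$ that respects the self-dualities. We identify $\mathsf H$ and $\mathsf H'$ in this way.

For each $c$, the difference $\langle c\mid\cdots\rangle_M-\langle c\mid\cdots\rangle_{M'}$ is a Wick sequence by (W). It is homologically trivial by (U). By Lemma 3.2, it vanishes.

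Let $\mathbb A$ be the tensor algebra on $\bigoplus_{k\ge0}\mathsf H(-k)$, regarded as a formal direct sum of motives. The morphisms $u_k$ and $u'_k$ define algebra homomorphisms
$$\varphi:\mathbb A\to\mathfrak h(M),\qquad\varphi':\mathbb A\to\mathfrak h(M').$$
We have just shown that $\varepsilon\varphi=\varepsilon'\varphi'$. By (2), there is a single morphism $d:\mathbb 1(-2n)\to\mathbb A\otimes\mathbb A$ such that
$$(\varphi\otimes\varphi)d=\Delta_M,\qquad(\varphi'\otimes\varphi')d=\Delta_{M'}.$$

Write $d=d_1\otimes d_2$ symbolically. Define $s:\mathfrak h(M)\to\mathbb A$ to be the composition of morphisms described by
$$s(x)=\varepsilon\big(x\cdot\varphi(d_1)\big)\,d_2,$$
and define $s'$ likewise. The diagonal formulas give $\varphi s=\mathrm{id}$ and $\varphi's'=\mathrm{id}$. The equality $\varepsilon\varphi=\varepsilon'\varphi'$ gives $s\varphi=s'\varphi'$.

Put $\gamma=\varphi's$ and $\gamma'=\varphi s'$. Then $\gamma\varphi=\varphi'$ and $\gamma'\varphi'=\varphi$. Since $\varphi$ and $\varphi'$ are split epimorphisms, $\gamma$ and $\gamma'$ are mutually inverse algebra homomorphisms, and $\varepsilon'\gamma=\varepsilon$.

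We have $\gamma u_k=u_k'$ for all $k$. Hence $\gamma$ induces $\psi$ on $H^2$, and by (2) it preserves the Chern classes. This proves the first assertion of Theorem A for moduli spaces.

In general, $(\star)$ is invariant under isogeny, so both $X$ and $X'$ are birational to moduli spaces. By the construction of Rieß [R1], birational hyper-Kähler varieties are related by a specialization of graphs of isomorphisms. This cycle is a Frobenius isomorphism, preserves the Chern classes, and induces a Hodge isometry on $H^2$. The first assertion follows.

For the converse, the Fujiki relation shows that a Frobenius isomorphism preserves the Beauville–Bogomolov form up to sign. The signature $(3,20)$ forces the sign to be positive. This proves Theorem A.

For Theorem B, Witt's theorem gives an isometry of $A$ sending $v$ to $(1,0,1-n)$. Together with the identity on the transcendental part, it defines an isogeny from $M$ to $S^{[n]}$. Now apply Theorem A.

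Derived equivalent varieties of $K3^{[n]}$-type are isogenous [MSY, §§0.3 and 2], which gives part 1 of Corollary C. Parts 2 and 3 hold for $S^{[n]}$ by [Vi] and [MN], and they are invariant under Frobenius isomorphisms. ∎

## 5. Hilbert schemes

**Proposition 5.1.** *$S^{[n]}$ is good.*

*Proof.* Property (U) is (Mon). By Lemma 3.1, it suffices to prove (W) with the unnormalized Chern character of the universal ideal sheaf $\mathcal I$. We do this for all $n\ge0$ at once. Below, $\mathrm{Res}$ denotes the coefficient of $\xi^{-1}$.

**Step 1: the recursion.** The nested Hilbert scheme $S^{[n-1,n]}$ is smooth of dimension $2n$. It parametrizes ideals $I\subset I'$ with $I'/I$ supported at a point of $S$; we give this copy of $S$ the index $0$. There is a universal sequence
$$0\to\mathcal I\to\mathcal I'\to\mathcal L\otimes\mathcal O_\Delta\to0 .$$

Take two-term locally free resolutions $V_1\to V_0$ of $\mathcal I$ and $V_1'\to V_0'$ of $\mathcal I'$. Then $S^{[n-1,n]}$ is a zero locus of the expected dimension in two ways [EGL, Ne].

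- Over $S^{[n-1]}\times S$, it is the locus of line quotients $V_0'\to\mathcal L$ that vanish on $V_1'$.
- Over $S^{[n]}\times S$, it is the locus of lines $\mathcal L\subset V_1$ that map to zero in $V_0$. This uses the triviality of $K_S$.

Put $\mathbf Y_{\mathcal I}(\xi)=\sum_i(-1)^ic_i(\mathcal I)\xi^{1-i}$. For a polynomial $h$, the projective bundle formula shows that $h(c_1\mathcal L)$ pushes forward to $\mathrm{Res}\,h/\mathbf Y_{\mathcal I'}$ and to $\mathrm{Res}\,h\mathbf Y_{\mathcal I}$, respectively.

Let $R$ be the graded polynomial ring on symbols $p_k(x)$ of degree $k\ge1$, linear in $x\in A$. We realize $p_k(x)$ as the codimension $k$ part of $\mathrm{pr}_*(\mathrm{ch}(\mathcal I)x)$. For $P\in R$ and $g_i\in\mathbb Q[\xi]$, the two pushforwards give the following identity on $S\times S^m$:
$$\mathrm{Res}\,h\int_{S^{[n]}}\mathbf Y_{\mathcal I}\,P(\mathcal I)\prod_i\tau(g_i)_i=\mathrm{Res}\,h\int_{S^{[n-1]}}\mathbf Y_{\mathcal I'}^{-1}\,P(\mathcal I'-e^\xi\mathcal O_\Delta)\prod_i\big(\tau(g_i)_i-g_i(\xi)\delta_{0i}\big).\tag{4}$$
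Here we used $\mathrm{ch}(\mathcal O_\Delta)=\Delta-2\,o\times o$. For $n=0$, both sides are zero.

With respect to the factor $0$, the class $P(\mathcal I'-e^\xi\mathcal O_\Delta)$ has no transcendental part. Its restriction to $o$ is $P^\xi(\mathcal I')$, where $P\mapsto P^\xi$ is the substitution
$$p_k(x)\mapsto p_k(x)-\mathrm{rk}(x)\,\xi^k/k!.$$

**Step 2: commuting operators.** Write
$$Y(\xi)=\mathbf Y_{\mathcal I}|_o=\xi+\sum_{k\ge1}y_k\xi^{1-k}.$$
Each $y_k$ is a polynomial in the $p_j(o)$, so it is fixed by $P\mapsto P^\xi$.

Consider sequences $\Phi=(\Phi_n)_{n\ge0}$ of linear maps $R\to\mathrm{CH}^*(S^m)$ such that $\Phi_n$ kills all multiples of monomials in the $y_k$ of degree greater than $2n$. Set $\Phi_{-1}=0$. Define operators $y_k$ and $T(\xi)=\sum_{j\ge0}T_j\xi^j$ on such sequences by
$$(y_k\Phi)_n(P)=\Phi_n(y_kP),\qquad (T(\xi)\Phi)_n(P)=\Phi_{n-1}(P^\xi).$$
These operators all commute.

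For fixed $n$ and $P$, only finitely many monomials in these operators can contribute to the value at $(n,P)$. Indeed, such a monomial has degree at most $2n$ in the $y_k$, and it has at most $n$ factors $T_j$, each with $j\le\deg P$.

Let $O$ be the completion of $\mathbb Q[y_k,T_j]$ for the grading $\deg y_k=k$, $\deg T_j=j+1$. By the preceding paragraph, $O$ acts continuously on our sequences. The series $Y$, $Y^{-1}$ and $T$ lie in
$$O\langle\xi^{\pm1}\rangle=\varprojlim_d\,(O/O_{\ge d})[\xi^{\pm1}].$$

For $\mathbf g=(g_1,\dots,g_m)$, put
$$\Phi(\mathbf g)_n(P)=\int_{S^{[n]}}P\prod_i\tau(g_i)_i.$$
Restricting (4) to $o$ in the factor $0$ gives
$$\mathrm{Res}\;h\,(Y-T/Y)\,\Phi(\mathbf g)=0.\tag{5}$$

By (1), we have $(\mathbf Y^{\pm1})^{\rm tr}=\pm Y^{\pm1}\,(\log(\mathbf Y/\xi))^{\rm tr}$. Moreover,
$$(\log(\mathbf Y/\xi))^{\rm tr}=-\sum_{k\ge0}(k+1)\,\tau(\xi^k)\,\xi^{-k-2}.$$
So the transcendental part of (4) in the factor $0$ is
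$$\mathrm{Res}\;h\,(Y+T/Y)\,\Psi=-\sum_i\mathrm{Res}\;h\,g_i\,(T/Y)\;\delta_{0i}\,\Phi(\mathbf g\smallsetminus g_i),\tag{6}$$
where
$$\Psi=-\sum_{k\ge0}(k+1)\,\xi^{-k-2}\,\Phi(\xi^k,\mathbf g).$$

**Step 3: solving the recursion.** Put $W=Y-T/Y$. Let $\bar O$ be the quotient of $O$ by the closed ideal generated by the coefficients of the negative powers of $\xi$ in $W$. By (5), this ideal kills every $\Phi(\mathbf g)$. We may therefore work over $\bar O$. By linearity and continuity, (6) holds for all $h\in\bar O\langle\xi\rangle$.

Over $\bar O$, the series
$$(Y+T/Y)^2=W^2+4T$$
has no negative powers of $\xi$, and it is congruent to $\xi^2$ modulo the maximal ideal. Weierstrass preparation writes it as $U^2\Sigma$, where
$$\Sigma=(\xi-t)^2-4q,$$
the elements $t,q$ lie in the maximal ideal of $\bar O$, and $U\in\bar O\langle\xi\rangle$ is congruent to $1$. Taking the square root congruent to $\xi$, we obtain
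$$Y+T/Y=U\sqrt\Sigma,\qquad T/Y=\tfrac12\big(U\sqrt\Sigma-W\big).$$

Write $[\ ]_+$ and $[\ ]_-$ for the parts with nonnegative and negative powers of $\xi$. Given a polynomial $f=F'$, take $h=U^{-1}[F/\sqrt\Sigma]_+$ in (6).

Then $hU\sqrt\Sigma-F$ has no positive powers of $\xi$, while $\Psi=O(\xi^{-2})$. So the left side of (6) is $\mathrm{Res}\,F\Psi=-\Phi(f,\mathbf g)$.

On the right side, $W$ contributes no residue. Writing $g=g_i$, the coefficient of $\delta_{0i}\Phi(\mathbf g\smallsetminus g_i)$ is therefore
$$-\tfrac12\,\mathrm{Res}\;\frac{F}{\sqrt\Sigma}\,\big[g\sqrt\Sigma\big]_- .$$

To evaluate it, substitute $\xi=t+\zeta+q/\zeta$. Then $\sqrt\Sigma=\zeta-q/\zeta$ and $d\xi/\sqrt\Sigma=d\zeta/\zeta$. If $G'=g$, then
$$g\sqrt\Sigma=\zeta\partial_\zeta G=\sum_{j\ge1}jG_j(\zeta^j-q^j\zeta^{-j}).$$
Each $\zeta^j+q^j\zeta^{-j}$ is a polynomial in $\xi$. Hence $[g\sqrt\Sigma]_-=-2\sum_j jq^jG_j\zeta^{-j}$, and the coefficient above equals $-C(f,g)$.

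We have proved
$$\Phi(f,\mathbf g)=\sum_iC(f,g_i)\,\delta_{0i}\,\Phi(\mathbf g\smallsetminus g_i),$$
where $t$ and $q$ act as operators. By induction on $m$, the classes $\Phi(\mathbf g)_n(P)$ form the Wick sequence attached to the linear form
$$\lambda(t^iq^j)=\big(t^iq^j\Phi(\emptyset)\big)_n(P).\qquad∎$$

## 6. Independence of the stability condition

We first express descendent integrals in K-theory. Choose nonzero multiples $k_1,\dots,k_m$ of $N$ with sum zero. Let $V_i$ be a derived Schur functor of degree $|k_i|$, applied to $\mathcal E_i$ if $k_i>0$ and to $\mathcal E_i^\vee$ if $k_i<0$. We call
$$V=V_1\otimes\dots\otimes V_m$$
a *test complex*. All twists cancel, so $V$ is an ordinary perfect complex on $M\times S^m$.

**Lemma 6.1.** *The descendent integrals of $M$ are determined by the classes $[R\mathrm{pr}_*V]\in K_0(S^m)_{\mathbb Q}$ of the test complexes. The formulas depend only on $S$, $N$ and $v$.*

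*Proof.* Start with the unnormalized class $u$. Regard each $u_j$ as a class on $M\times S$, and put $u(k)=\sum_jk^ju_j$.

The Adams operation $\psi^k$ is an integral combination of Schur functors of degree $|k|$, composed with duality if $k<0$. The class $u(k)$ is obtained from $\mathrm{ch}(\psi^k\mathcal E)$ by dividing its $\mathfrak h^{2i}(S)$-component by $k^i$ and then multiplying by $\sqrt{\mathrm{td}_S}$.

Grothendieck–Riemann–Roch therefore determines the classes
$$\mathrm{pr}_*\big(\mathrm{td}(M)\,u(k_1)_1\cdots u(k_m)_m\big)$$
for all $k_i$ as above. They are polynomial in the $k_i$, so they are determined for all rational $k_i$ with sum zero.

Now let the $k_i$ be arbitrary, with sum $s$. Add $K$ further factors $u(-s/K)$, and pair each of them with $v/v^2$. With $\ell=u_1(v)/v^2$, their product is
$$\big(1-s\ell/K+O(K^{-2})\big)^K.$$
This is a polynomial in $1/K$ with constant term $e^{-s\ell}$. Extracting the constant term gives the displayed pushforward for the normalized class and arbitrary $k_i$.

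Comparing coefficients in the $k_i$ gives all descendent integrals with $\mathrm{td}(M)$ inserted. By (2), $\mathrm{td}(M)^{-1}$ is a universal polynomial in contractions of the $u_j$. Inserting it removes the Todd class. ∎

We use Halpern-Leistner's virtual non-abelian localization theorem [HL3, Thm 1.9 and Cor. 3.16] in the following form; see also [KM, Thm 5.6 and Rem. 5.7].

**(Loc)** *Let $\mathcal X$ be a quasi-smooth derived stack of finite type with affine diagonal. Suppose it has a $\Theta$-stratification whose unstable strata have centers $\mathcal Z_j$. Assume that $\mathcal X$, $\mathcal X^{ss}$ and the $\mathcal Z_j$ have proper good moduli spaces. Let $Z$ be a smooth projective variety and $V$ a perfect complex on $\mathcal X\times Z$. Then, in $K_0(Z)$,*
$$[R\mathrm{pr}_*V]=[R\mathrm{pr}_*(V|_{\mathcal X^{ss}\times Z})]+\sum_j[R\mathrm{pr}_*V^{(j)}].$$
*Here $V^{(j)}$ is a perfect complex on $\mathcal Z_j\times Z$, namely the weight zero part of $V$ divided by the Euler class of the virtual normal complex.*

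**Proposition 6.2.** *The descendent integrals of $M_\sigma(v)$ do not depend on the generic stability condition $\sigma\in\mathrm{Stab}^\dagger$.*

*Proof.* Since $\mathrm{Stab}^\dagger$ is connected, it suffices to compare generic $\sigma$ near a fixed $\sigma_0$. We may move $\sigma$ within its chamber to make it rational.

Let $\mathfrak M$ be the derived stack of $\sigma_0$-semistable objects of class $v$ and fixed phase. Its tangent complex at $E$ is $R\mathrm{Hom}(E,E)[1]$, so it is quasi-smooth.

For $\sigma$ near $\sigma_0$, the Harder–Narasimhan filtrations for $\sigma$ give a $\Theta$-stratification of $\mathfrak M$. Its unstable centers are products $\prod_{i=1}^k\mathfrak M_\sigma(v_i)$ of stacks of semistable objects, with $k\ge2$. All these stacks have proper good moduli spaces. For these facts, see [HL1, Thm 6.5.3], [HL2, Lemma 1.2.3 and §4.4], [AHH, §7] and [BL+, Thm 21.24].

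By [STV], the derived Picard stack of $S$ is the product of its truncation with
$$\mathbf D=\mathrm{Spec}\,\mathbb C[\epsilon],\qquad\deg\epsilon=-1,$$
and the tangent map of the determinant morphism is the trace. Fix a nonzero twisted vector bundle $E_0$. Then $E\mapsto\det(E\otimes E_0^\vee)$ gives a morphism $\kappa:\mathfrak M\to\mathbf D$. On obstruction spaces, it induces a nonzero multiple of the surjection
$$\mathrm{tr}:\mathrm{Ext}^2(E,E)\to H^2(\mathcal O_S).$$

Put $\mathcal X=\mathfrak M\times_{\mathbf D}\mathrm{Spec}\,\mathbb C$. This stack is quasi-smooth and has the same truncation as $\mathfrak M$. It does not depend on $\sigma$. Its $\sigma$-semistable locus is smooth, and is the usual $\mathbb G_m$-gerbe over $M_\sigma(v)$. Its unstable centers are
$$\mathcal Z=\Big(\prod_{i=1}^k\mathfrak M_\sigma(v_i)\Big)\times_{\mathbf D}\mathrm{Spec}\,\mathbb C .$$

The determinant of the first factor gives a second morphism $\mathcal Z\to\mathbf D$. Let $\iota:\mathcal Z'\to\mathcal Z$ be its derived fibre. Since $k\ge2$, the map
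$$\Big(\sum_i\mathrm{tr}_i,\ \mathrm{tr}_1\Big):\bigoplus_i\mathrm{Ext}^2(E_i,E_i)\to\mathbb C^2$$
is surjective. So $\mathcal Z'$ is quasi-smooth, and $\iota_*\mathcal O_{\mathcal Z'}$ is bounded and coherent.

Pulling back the triangle $\mathbb C[1]\to\mathbb C[\epsilon]\to\mathbb C$ gives an exact triangle
$$\iota_*\mathcal O_{\mathcal Z'}[1]\to\mathcal O_{\mathcal Z}\to\iota_*\mathcal O_{\mathcal Z'}.$$
Tensor it with any perfect complex on $\mathcal Z\times S^m$ and push forward to $S^m$. All three terms remain bounded and coherent, because $\mathcal Z$ has a proper good moduli space. The outer terms have opposite classes, so the middle term has class zero.

Thus all correction terms in (Loc) vanish. The class of the pushforward of a test complex from $M_\sigma(v)$ equals that of its pushforward from $\mathcal X$, which is independent of $\sigma$. Lemma 6.1 finishes the proof. ∎

We may now speak of *good vectors*. Goodness is preserved by $v\mapsto-v$ and by $v\mapsto e^Dv$ for a divisor $D$. Indeed, shifts and twists by line bundles change $u$ by the corresponding isometry, which acts as $\pm1$ on the transcendental part.

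In particular, Proposition 5.1 shows that **every vector of rank one on an untwisted K3 surface is good**.

## 7. Removing the Brauer class in rank zero

**Lemma 7.1.** *Let $Z$ be a projective scheme, $\mathcal J$ a constructible étale sheaf of finite abelian groups on $Z$, and $\mathcal T$ a $\mathcal J$-torsor. Let $F$ be a coherent sheaf with an $\mathcal O_Z$-linear action of $\mathcal J$. Then $F$ and its twist $F^{\mathcal T}$ have the same class in $G_0(Z)_{\mathbb Q}$.*

*Proof.* The difference $d(F)=[F^{\mathcal T}]-[F]$ is additive in equivariant exact sequences. We use induction on $\dim\mathrm{Supp}\,F$, for all $Z$ at once. Filtering $F$ by means of ideal sheaves, we may assume that $Z$ is integral and is the support of $F$. By induction, an equivariant map that is generically an isomorphism does not change $d$.

Let $\nu:Z'\to Z$ be the normalization in a finite extension of the function field, of degree $e$. Choose the extension so that $\mathcal J$ becomes generically constant and $\mathcal T$ generically trivial.

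For large $k$, there is a generic isomorphism $\mathcal O(-k)^{\oplus e}\to\nu_*\mathcal O_{Z'}$. Therefore
$$\nu_*d(\nu^*F)=e\,[\mathcal O(-k)]\,d(F).$$
So we may assume that $Z$ is normal, that $\mathcal J$ is generically a constant group $J_0$, and that $\mathcal T$ is generically trivial. We may also assume that $F$ is torsion free.

Since $Z$ is normal, restriction to the generic point defines a homomorphism from $\mathcal J$ to the constant sheaf $J_0$. Inside the generic fibre of $F$, form the coherent sheaf
$$F'=\sum_{g\in J_0}gF\supset F .$$
The sheaf $\mathcal J$ acts on $F'$ through $J_0$. The $J_0$-torsor induced by $\mathcal T$ is generically trivial, hence trivial by normality. Thus $d(F)=d(F')=0$. ∎

**Proposition 7.2.** *A vector $v=(0,\beta,\chi)$ has the same descendent integrals on $(S,\alpha)$ as on the untwisted surface $S$.*

*Proof.* After a shift and a twist by a line bundle, we may assume that $\beta$ is effective and $\chi\ne0$. By Proposition 6.2, we may use the moduli spaces $M_\alpha$ and $M_0$ of stable one-dimensional sheaves. In both cases we use the slope $\int\mathrm{ch}_2/(c_1\cdot H)$, for the same generic polarization $H$.

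Both spaces map to $|\beta|$ by taking Fitting supports. Let $\pi:\mathcal C\to|\beta|$ be the universal curve.

Since $B$ is orthogonal to $\mathrm{NS}(S)$, our $\mu_N$-gerbe has degree zero on every component of every curve. It is therefore trivial on each fibre of $\pi$. By proper base change, it is trivial on $\mathcal C$ étale locally over $|\beta|$.

A trivialization is a twisted line bundle $L$ with an isomorphism $L^N\simeq\mathcal O$. The local isomorphism classes of trivializations form a torsor $\mathcal T$ under the constructible sheaf $\mathcal J=R^1\pi_*\mu_N$.

Let $E$ be a family of sheaves on these curves, regarded as a family on $S$. Let $\mathbb S$ be a Schur functor of degree divisible by $N$, possibly composed with duality. We claim that there are canonical isomorphisms of cohomology sheaves
$$\mathcal H^j(\mathbb S(E\otimes L))\simeq\mathcal H^j(\mathbb S(E)).\tag{7}$$

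Indeed, étale locally near the support, $L$ is isomorphic to the restriction of a trivialization of the ambient gerbe. A choice of such an isomorphism identifies the two complexes in (7). Two choices differ locally by an $N$-th root of unity, which acts trivially on $\mathbb S$. So the identifications of cohomology sheaves glue. The same argument applies to test complexes, and the isomorphisms are compatible with tensor products of the line bundles.

By (7), $E$ and $E\otimes L$ have the same image under $\psi^N$, and hence the same Chern character. This applies to all subsheaves as well. So $E\mapsto E\otimes L$ preserves Mukai vectors and stability.

It follows that $\mathcal J$ acts on $M_0$ over $|\beta|$, and that $M_\alpha$ is the twist of $M_0$ by $\mathcal T$. Let $V_0$ and $V_\alpha$ be corresponding test complexes. By (7), the sheaves $\mathcal H^j(V_0)$ are $\mathcal J$-equivariant, and their twists are the $\mathcal H^j(V_\alpha)$. By flat base change, the same holds for their higher direct images on $|\beta|\times S^m$.

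Lemma 7.1 now shows that $V_0$ and $V_\alpha$ have the same pushforward in $K_0(|\beta|\times S^m)_{\mathbb Q}$, and hence in $K_0(S^m)_{\mathbb Q}$. Apply Lemma 6.1. ∎

## 8. Changing the rank

**Proposition 8.1.** *Let $r_0=0$, or let $r_0=1$ with $\alpha$ trivial. If all vectors of rank $r_0$ on $(S,\alpha)$ are good, then all vectors on $(S,\alpha)$ are good.*

This implies Theorem 3.3. The case $r_0=1$ shows that all untwisted vectors are good. Proposition 7.2 then shows that all twisted vectors of rank zero are good. The case $r_0=0$ gives the rest.

### 8.1. Admissible pairs

Let $v,a$ be vectors, and let $\Pi$ be the saturation of $\mathbb Zv+\mathbb Za$ in $\Lambda$. Call the pair $(v,a)$ *admissible* if the following conditions hold.

1. $\Pi$ has signature $(1,1)$, the number $b=(v,a)$ is positive, and $v'=v+a$ is primitive.
2. No $(-2)$-class in $\Pi$ is orthogonal to $v$.
3. Neither $v$ nor $a$ is a sum of two or more classes $s\in\Pi$ with $s^2\ge-2$ and $(s,v)>0$.

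These conditions depend only on the triple $(\Pi,v,a)$.

**Lemma 8.2.** *In the setting of Proposition 8.1, let $v$ have rank $r\ne r_0$. Then there are admissible pairs $(v,a)$ with $\mathrm{rk}(v+a)=r_0$ and $a^2$ arbitrarily large.*

*Proof.* Fix a primitive ample class $H$. We first choose a vector $a_0$ of large square such that $v+a_0$ is primitive of rank $r_0$.

If $r_0=1$, take $a_0=(1-r,H,j)$ for a suitable integer $j$.

If $r_0=0$, take $a_0=(0,H,j)-v$. A prime dividing $a_0$ divides $r$, and each such prime excludes at most one residue class of $j$. So $a_0$ is primitive for all $j$ in an arithmetic progression. Its square is a nonconstant linear function of $j$, and can be made large.

Now put $a=e^{kH}a_0$ with $k\in\mathbb Z$. Then $a$ is primitive, $a^2=a_0^2$, and $\mathrm{rk}(v+a)=r_0$.

The number $b=(v,a)$ is a polynomial in $k$. If $r\neq0$, its leading term is $r(r-r_0)H^2k^2/2$, which is positive. If $r=0$, its leading term is $(c_1(v)\cdot H)k$, which is nonzero by the Hodge index theorem. So $b\to+\infty$ as $k$ tends to infinity in a suitable direction.

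The polynomial $v\wedge e^{kH}a_0\in(\bigwedge^2\Lambda)[k]$ has no complex zero. Indeed, a zero would give $v^2=r^2a_0^2/(r_0-r)^2$, which is false for large $a_0^2$. Hence its coordinates generate an ideal of $\mathbb Z[k]$ containing a positive integer $K$. The index of $\mathbb Zv+\mathbb Za$ in $\Pi$ therefore divides $K$.

Take $k$ divisible by $K$. Any prime dividing $v+a$ divides $K$, and $v+a\equiv v+a_0\pmod K$. So $v+a$ is primitive.

As $b\to\infty$, the lattice $\Pi$ has signature $(1,1)$, and
$$d:=|\mathrm{disc}\,\Pi|\ge(b^2-v^2a^2)/K^2\to\infty.$$
Let $x\in\{v,a\}$, and let $s\in\Pi$ satisfy $s^2\ge-2$. If $s$ is not proportional to $x$, then
$$(s,x)^2\ge d-2x^2.\tag{8}$$

For large $d$, this gives condition 2. It also shows that $x$ is not a sum of two or more classes $s$ with $s^2\ge-2$ and $(s,x)>0$. Indeed, each summand would satisfy $0<(s,x)<x^2$, and it could not be proportional to the primitive class $x$.

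To obtain condition 3, it remains to show that $s^2\ge-2$ and $(s,v)>0$ imply $(s,a)>0$. Suppose instead that $(s,a)\le0$, and write $s=\mu v+\nu a$. Inverting the Gram matrix gives $\mu<0<\nu$, and we know that $K\mu\in\mathbb Z$. Hence
$$-2\le s^2=\mu(s,v)+\nu(s,a)\le-(s,v)/K.$$
So $0<(s,v)\le2K$, which contradicts (8) for large $d$. ∎

### 8.2. The extension correspondence

Let $(v,a)$ be admissible. Choose $\omega\in\Pi^\perp\otimes\mathbb R$ with $\omega^2>0$ and $\omega^\perp\cap\Lambda=\Pi$. By condition 2, after changing the sign of $\omega$ if necessary, there is $\sigma_0\in\mathrm{Stab}^\dagger$ with central charge $(-v+i\omega,\cdot)$.

We work in the abelian category of $\sigma_0$-semistable objects of phase one. Its stable objects have classes $s\in\Pi$ with $s^2\ge-2$ and $(s,v)>0$. By condition 3, $\sigma_0$ is generic for both $v$ and $a$.

Choose $\sigma_+$ near $\sigma_0$ and generic for $v'$, such that $a$ has smaller phase than $v'$. Put
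$$M=M_{\sigma_0}(v),\qquad M_a=M_{\sigma_0}(a),\qquad M'=M_{\sigma_+}(v').$$
Let $\mathcal F$ be the universal object of $M'$, with normalized class $u'$.

Fix $G\in M_a$. Its Mukai vector in $\mathrm{CH}^*(S)$ is $a+z$, where $z=z(G)$ is a zero-cycle of degree zero.

**Lemma 8.3.** *There are a smooth variety $P$, morphisms $p:P\to M$ and $j:P\to M'$, and a class $\xi\in\mathrm{CH}^1(P)$ with the following properties. Put $\ell=(j^*u'_1(v)-b\xi)/v^2$. Then*
$$p^*u=e^{-\ell}\big(j^*u'-e^\xi(a+z)\big),\qquad p_*\big((\xi-\ell)^{b-1}\big)=1,$$
$$j_*\big((-\xi)^i\big)=c_{i+1+(a,v')}\big((a+z,u')\big)\qquad(i\ge0).$$
*In the last formula, $(a+z,u')$ is regarded as a Chern character.*

*Proof.* For $E\in M$, the objects $E$ and $G$ are non-isomorphic and stable of the same phase. So $\mathrm{Hom}(E,G)=\mathrm{Ext}^2(E,G)=0$ and $\dim\mathrm{Ext}^1(E,G)=b$. Let $p:P\to M$ be the étale locally trivial $\mathbb P^{b-1}$-bundle of nonsplit extensions
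$$0\to G\to F\to E\to0.$$
The only proper nonzero subobject of such an $F$ is $G$. Hence $F$ is $\sigma_+$-stable (cf. [BM2, Lemma 9.3]). This defines $j$.

Conversely, every $F\in M'$ is $\sigma_0$-semistable. A nonzero map $G\to F$ is injective, and its cokernel is semistable of class $v$, hence stable. Moreover, $\mathrm{Hom}(F,G)=0$ by $\sigma_+$-stability. Thus the extension is nonsplit, and $\mathrm{Ext}^2(G,F)=0$.

These constructions work in families. So $P$ also represents pairs consisting of $F\in M'$ and a line in $\mathrm{Hom}(G,F)$.

Represent $R\mathcal Hom_{\rm pr}(G,\mathcal F)$ by a two-term complex $V^0\to V^1$ of possibly twisted vector bundles on $M'$. Let $\mathcal L$ be the tautological line subbundle on $\mathbb P(V^0)$. Then $P$ is the zero scheme of $\mathcal L\to V^1$. Its expected dimension is
$$v'^2+1-(a,v')=v^2+b+1=\dim P.$$

Put $\xi=c_1(\mathcal L)$. Since $\mathrm{ch}(V^1-V^0)=(a+z,u')$, the projective bundle formula gives the stated formula for $j_*$. To use the normalized $u'$, we twist $\mathcal F$ and $\mathcal L$ formally by the same rational divisor, which preserves the formula.

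The cone of $\mathcal L\boxtimes G\to j^*\mathcal F$ agrees with $p^*\mathcal E$ up to a twisted line bundle. Normalizing its Mukai vector gives the formula for $p^*u$. On a fibre of $p$, the universal extension has subobject $\mathcal O(1)\boxtimes G$ and constant quotient. So $\xi-\ell$ restricts to the hyperplane class, which gives the formula for $p_*$. ∎

### 8.3. Proof of Proposition 8.1

Let $v$ have rank different from $r_0$, and take an admissible pair $(v,a)$ as in Lemma 8.2. Then $M'$ is good by hypothesis.

Compute $\langle c\mid f_1,\dots,f_m\rangle_M$ by pulling back to $P$, multiplying by $(\xi-\ell)^{b-1}$, and pushing forward to $M'$. By Lemma 8.3, the result is a linear combination of descendent integrals of $M'$, modified in two ways: some factors of $S$ are contracted with $z$, and some new factors carry the cycle $z$. The coefficients do not depend on $G$.

Now apply (W) for $M'$. Contracting $\delta$ with one copy of $z$ gives $z$, and contracting it with two copies gives zero. We obtain
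$$\langle c\mid f_1,\dots,f_m\rangle_M=\sum_\pi e_\pi\prod_{\{i,k\}\in\pi}\delta_{ik}\prod_{i\text{ unmatched}}z(G)_i\qquad\text{for all }G\in M_a.\tag{9}$$
Here $\pi$ runs over all partial matchings of $\{1,\dots,m\}$, and the numbers $e_\pi\in\mathbb Q$ do not depend on $G$.

The terms of (9) with $\pi$ perfect are those obtained by formally setting $z=0$ in Lemma 8.3. Their sum is
$$\sum_{k\ge0}\partial^k\langle c_k\mid f_1,\dots,f_m\rangle_{M'},\qquad c_k=\frac1{k!}\,j_*\big(p^*c\cdot(\xi-\ell)^{b-1}(-\ell)^k\big)\Big|_{z=0}.\tag{10}$$
The sum is finite. Each $c_k$ is a polynomial in the $u'_i(x)$ with $x\in A$, and it is independent of $m$ and of the $f_i$. By Lemma 3.1, (10) is a Wick sequence.

To prove (W), we must remove the other terms of (9). We do so by averaging over $G$.

**Step 1.** *For every vector $v$, every $c$ of degree $\dim M$, and every $m\ge1$, the zero-cycle $\langle c\mid1,\dots,1\rangle_M\in\mathrm{CH}_0(S^m)$ vanishes.*

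If $v$ has rank $r_0$, this follows from (W), since the products of the $\delta_{ik}$ have positive dimension.

Otherwise, choose $a$ with $\dim M_a\ge2m$. The zero-dimensional part of (9) reads
$$\langle c\mid1,\dots,1\rangle_M=e_\emptyset\,z(G)^{\times m}\qquad\text{for all }G\in M_a.$$
Suppose that $e_\emptyset\ne0$. Then $z(G)^{\times m}$ is independent of $G$.

The map $G\mapsto z(G)^{\times m}$ is induced by the correspondence $\prod_i(\tau_0)_i\in\mathrm{CH}^{2m}(M_a\times S^m)$, formed with the universal class of $M_a$. By Mumford's theorem [Vo, Ch. 10], a correspondence that is constant on points acts as zero on holomorphic forms of positive degree.

Let $\eta$ be the symplectic form of $S$. Our correspondence sends $\eta^{\boxtimes m}$ to $\theta(\eta)^m$. This is nonzero, because $\theta(\eta)$ is symplectic and $2m\le\dim M_a$. The contradiction shows that $e_\emptyset=0$, which proves Step 1.

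**Step 2: property (W).** Fix an admissible pair as above. An ample class on $M_a$ has the form $u_1(x)$ with $x\in A$. Rescale its top power to a zero-cycle $\sum_Gn_G[G]$ of degree one. Step 1, applied to the vector $a$, gives
$$\sum_Gn_G\,z(G)^{\times i}=0\qquad\text{for all }i\ge1.$$
Average (9) with the weights $n_G$. All terms with an unmatched index disappear. So $\langle c\mid\cdots\rangle_M$ equals the Wick sequence (10).

**Step 3: property (U).** In cohomology, $z=0$. So Lemma 8.3 expresses $\int_M\prod_iu_{k_i}(x_i)$ as a linear combination of integrals over $M'$ of monomials in the classes $u'_k(x_i)$, $u'_k(v)$ and $u'_k(a)$. The coefficients depend only on the Gram matrix of $v,a,x_1,\dots,x_m$.

Thus, whenever $M'$ satisfies (3), the integral over $M$ is a universal function of this Gram matrix. We identify that function by computing it on another surface.

Let $S_0$ be an untwisted K3 surface whose Néron–Severi lattice is the hyperbolic plane. Its lattice $\Lambda_0$ is unimodular, so all its moduli spaces for primitive vectors are fine.

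Choose a basis $e_1,e_2$ of $\Pi$ in which $v$ and $a$ have positive first coordinates. Choose a primitive $D\in\mathrm{NS}(S_0)$ with $D^2=e_2^2$. Then
$$e_1\mapsto(1,0,-e_1^2/2),\qquad e_2\mapsto(0,D,-(e_1,e_2))$$
is a primitive isometric embedding $\Pi\to\Lambda_0$. The image of $(v,a)$ is an admissible pair of vectors of positive rank. By Witt's theorem, the embedding extends to an isometry $H^*(S,\mathbb Q)\to H^*(S_0,\mathbb Q)$, which we use to transport the $x_i$.

On $S_0$, the moduli spaces for the images of both $v$ and $v+a$ satisfy (3), by (Mon) and Proposition 6.2. So the universal function equals the right side of (3). This proves (U) for $M$.

Proposition 8.1, and with it Theorem 3.3, is proved. ∎

## References

[Ab] R. Abuaf, *Derived invariance of holomorphic two-forms and homological motives of stably holomorphically symplectic varieties*, arXiv:2611.11708.

[Ad] N. Addington, *On two rationality conjectures for cubic fourfolds*, Math. Res. Lett. 23 (2016).

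[AHH] J. Alper, D. Halpern-Leistner, J. Heinloth, *Existence of moduli spaces for algebraic stacks*, Invent. Math. 234 (2023).

[BL+] A. Bayer, M. Lahoz, E. Macrì, H. Nuer, A. Perry, P. Stellari, *Stability conditions in families*, Publ. Math. IHÉS 133 (2021).

[BM1] A. Bayer, E. Macrì, *Projectivity and birational geometry of Bridgeland moduli spaces*, J. Amer. Math. Soc. 27 (2014).

[BM2] A. Bayer, E. Macrì, *MMP for moduli of sheaves on K3s via wall-crossing*, Invent. Math. 198 (2014).

[BV] A. Beauville, C. Voisin, *On the Chow ring of a K3 surface*, J. Algebraic Geom. 13 (2004).

[Br] T. Bridgeland, *Stability conditions on K3 surfaces*, Duke Math. J. 141 (2008).

[Bü] T.-H. Bülles, *Motives of moduli spaces on K3 surfaces and of special cubic fourfolds*, arXiv:1806.08284.

[EGL] G. Ellingsrud, L. Göttsche, M. Lehn, *On the cobordism class of the Hilbert scheme of a surface*, J. Algebraic Geom. 10 (2001).

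[FV] L. Fu, C. Vial, *A motivic global Torelli theorem for isogenous K3 surfaces*, Adv. Math. 383 (2021).

[HL1] D. Halpern-Leistner, *On the structure of instability in moduli theory*, arXiv:1411.0627.

[HL2] D. Halpern-Leistner, *Derived Θ-stratifications and the D-equivalence conjecture*, arXiv:2010.01127.

[HL3] D. Halpern-Leistner, *A categorical perspective on non-abelian localization*, arXiv:2509.24009.

[H1] D. Huybrechts, *Motives of isogenous K3 surfaces*, Comment. Math. Helv. 94 (2019); arXiv:1705.04063.

[H2] D. Huybrechts, *The K3 category of a cubic fourfold*, Compos. Math. 153 (2017).

[HM] D. Huybrechts, D. Mattei, *The special Brauer group and twisted Picard varieties*, preprint (2023).

[KM] I. Karpov, M. Moreira, *Generalized K-theoretic invariants and wall-crossing via non-abelian localization*, arXiv:2512.22360.

[KL] Y.-H. Kiem, J. Li, *Localizing virtual cycles by cosections*, J. Amer. Math. Soc. 26 (2013).

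[MZ] A. Marian, X. Zhao, *On the group of zero-cycles of holomorphic symplectic varieties*, Épijournal Géom. Algébrique 4 (2020).

[M1] E. Markman, *Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces*, J. Reine Angew. Math. 544 (2002).

[M2] E. Markman, *On the monodromy of moduli spaces of sheaves on K3 surfaces*, J. Algebraic Geom. 17 (2008).

[M3] E. Markman, *Rational Hodge isometries of hyper-Kähler varieties of $K3^{[n]}$ type are algebraic*, Compos. Math. 160 (2024).

[MN] D. Maulik, A. Neguţ, *Lehn's formula in Chow and conjectures of Beauville and Voisin*, J. Inst. Math. Jussieu 21 (2022).

[MSY] D. Maulik, J. Shen, Q. Yin, *On the Orlov conjecture for hyper-Kähler varieties via hyperholomorphic bundles*, arXiv:2601.20289.

[Ne] A. Neguţ, *Shuffle algebras associated to surfaces*, Selecta Math. 25 (2019).

[Nek] N. Nekrasov, *BPS/CFT correspondence: non-perturbative Dyson–Schwinger equations and qq-characters*, J. High Energy Phys. (2016).

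[Ob] G. Oberdieck, *Universality of descendent integrals over moduli spaces of stable sheaves on K3 surfaces*, SIGMA 18 (2022), 076.

[PM] Y. Prieto-Montañez, *On hyperkähler manifolds of $K3^{[n]}$-type with large Picard number*, arXiv:2408.16610.

[R1] U. Rieß, *On the Chow ring of birational irreducible symplectic varieties*, Manuscripta Math. 145 (2014).

[R2] U. Rieß, *On Beauville's conjectural weak splitting property*, Int. Math. Res. Not. (2016).

[STV] T. Schürg, B. Toën, G. Vezzosi, *Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes*, J. Reine Angew. Math. 702 (2015).

[To] Y. Toda, *Moduli stacks and invariants of semistable objects on K3 surfaces*, Adv. Math. 217 (2008).

[Vi] C. Vial, *On the motive of some hyperKähler varieties*, J. Reine Angew. Math. 725 (2017).

[Vo] C. Voisin, *Hodge Theory and Complex Algebraic Geometry II*, Cambridge University Press, 2003.

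[Yo] K. Yoshioka, *Moduli spaces of twisted sheaves on a projective variety*, Adv. Stud. Pure Math. 45 (2006).
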